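# Incremental Shortest Paths with Subpolynomial Dependence on the Prediction Error

Claude

*Autonomous unpublished manuscript*

## Abstract

McCauley, Moseley, Niaparast, Niaparast and Singh maintain $(1+\epsilon)$-approximate single-source distances in a directed graph under $m$ edge insertions in time $\tilde O(m\kappa\log W/\epsilon)$, where $\kappa$ is the error of a prediction of the insertion sequence. We replace the factor $\kappa$ by $2^{O((\log\kappa)^{2/3}(\log\log m)^{1/3})}$, and by $2^{O(\sqrt{\log\kappa\log\log m})}$ when $\epsilon\ge1/\mathrm{polylog}\,m$. Without predictions, the same bounds hold with $\kappa=m$. This improves the running times of the recent almost-linear algorithms based on interior point methods. Our only graph subroutine is Dijkstra's algorithm. The algorithms are randomized and assume an oblivious adversary.

## 1. Introduction

A directed graph on $n=O(m)$ vertices receives edges $\sigma=e_1,\dots,e_m$ with weights in $[1,W]$, where $W\ge2$. After each insertion, an explicit array must hold a $(1+\epsilon)$-approximation of the distance from a fixed source to every vertex.

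In the model of [1], we are first given a prediction $\hat\sigma=\hat e_1,\dots,\hat e_m$. The edges within each sequence are distinct. The error of $e_t$ is the absolute difference between $t$ and its position in $\hat\sigma$, which is taken to be $m+1$ if the edge is absent. Let $\mathrm{HIGH}(\tau)$ be the set of edges of $\sigma$ with error greater than $\tau$, and put
$$\kappa=\max\Big\{2,\ \min_{\tau\ge0}\big(\tau+|\mathrm{HIGH}(\tau)|\big)\Big\}.$$
As shown in [1], the minimum is at most the largest error of an edge, and at most twice the edit distance between the sequences. Throughout, $\tilde O$ hides factors polylogarithmic in $m$.

### Previous results

**With predictions.** The main theorem of [1] gives total time $\tilde O(m\kappa\log W/\epsilon)$. The offline problem takes time $\tilde O(m\log W/\epsilon)$ [1, 2].

**Without predictions.** For constant $\epsilon$, combinatorial algorithms achieve $\tilde O(n^2\log W)$ [3] and, with randomization, $\tilde O(m^{4/3}\log W)$ [5]. Liu [6] obtained deterministic time $m^{1+o(1)}\log W$ for $\epsilon\ge\exp(-\log^{0.99}m)$. Cui, Li, Miao and Wang [7] recently obtained deterministic time $m^{1+o(1)}\log W/\epsilon$ for all $\epsilon\le 1$.

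The incremental algorithms of [6, 7] are interior point methods. They use the min-ratio cycle structure of [8], whose time bound per operation is $\exp(O(\log^{167/168}m\log\log m))$. A newer min-ratio cycle structure appears in [9]. We have not worked out the effect of substituting it, and we compare with the bounds proved in [6, 7].

The best previous bound with predictions was therefore $\min\{\tilde O(m\kappa),m^{1+o(1)}\}\cdot\log W/\epsilon$, except on very dense graphs.

### New results

Write
$$\Gamma(q)=\begin{cases}2^{O(\sqrt{\log q\,\log\log m})}&\text{if }\epsilon\ge1/\mathrm{polylog}\,m,\\[2pt] 2^{O((\log q)^{2/3}(\log\log m)^{1/3})}&\text{for arbitrary }\epsilon\in(0,1].\end{cases}$$
The input is fixed independently of the algorithm's coins. "With high probability" (w.h.p.) means with probability at least $1-m^{-C}$, for any desired constant $C$.

**Theorem 1.** Given $\hat\sigma$, but not $\kappa$, one can maintain $(1+\epsilon)$-approximate single-source distances in expected total time
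$$\tilde O\big(m\,\Gamma(\kappa)\log W/\epsilon\big).$$
The estimates never fall below the true distances. With high probability, all estimates are accurate at all times.

**Theorem 2.** Suppose an initial graph receives $q$ batches of insertions, where $2\le q\le m$, and has at most $m$ edges in total. Without predictions, the same guarantee can be maintained after every batch in expected total time $\tilde O(m\,\Gamma(q)\log W/\epsilon)$.

Theorem 1 implies the bound $\tilde O(m\kappa^{\gamma}\log W/\epsilon)$ for every fixed $\gamma>0$. For constant $\epsilon$, Theorem 2 solves the standard incremental problem in time
$$m\cdot2^{O(\sqrt{\log m\log\log m})}\log W.$$

The algorithms of [1, 6, 7] are deterministic, and [1, 7] also treat deletions. Ours are Monte Carlo and treat insertions only. We make no claim against adaptive adversaries.

### Approach and credit

We keep a hierarchy of lazy Dijkstra searches. A search visits a vertex only if it can improve the label past a deadline. Deadlines are demanding for most label values, but lenient near a few random ones. A path with a large accumulated error has many starting points from which an improvement survives to the end of the path, so some lenient value catches it. A vertex whose label barely changes is unlikely to be near a lenient value, so it is rarely visited.

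Lazy propagation and the sampling of distance ranges come from Chechik and Zhang [4] and from Kyng, Meierhans and Probst Gutenberg [5]. The latter also observed that one repaired segment can propagate along an obliviously chosen path. Recursion on the vertices whose distances may have dropped appears in [1, 6]. Lemma 5 is a form of Riesz's rising-sun argument, and Lemma 7 adapts the offline algorithms of [1, 2]. The new ingredients are the recursive random deadlines (Sections 3–5) and a reduction from predictions to batches (Section 6).

## 2. Normalization and the batch structure

We use a real RAM with floor and uniform random sampling. We may assume $\epsilon\ge1/m$, since otherwise we can recompute after every insertion.

A *problem* has nonnegative edge weights $w$ and initial labels $a:V\to[0,1]$. For a graph $G$, define
$$d_G(v)=\min_u\big(a(u)+\mathrm{dist}_G(u,v)\big)\in[0,1].$$

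For each power of two $2\le L\le4nW$, divide the original weights by $L$, label the source $0$, and label all other vertices $1$. An upper bound on $d_G(v)$ that is less than $1$, multiplied by $L$, is an upper bound on the original distance. If that distance lies in $(L/4,L/2]$, additive error $\epsilon/4$ gives a $(1+\epsilon)$-approximation. We output the least such bound over all $L$, or $\infty$ if there is none.

At the cost of a factor $O(\log(nW))$ and a rescaling of $\epsilon$, it thus suffices to solve one problem with additive error $5\epsilon$. We take $\epsilon$ to be a power of two with $1/\epsilon=O(m)$. All graphs below have $O(m)$ vertices and edges.

For vertex weights $\mu$, write $\mu(A)=\sum_{v\in A}\mu(v)$ and
$$\mathrm{drop}(G,H)=\sum_v\mu(v)\big(d_G(v)-d_H(v)\big).$$

Our main tool holds a current graph $G_t$ and a nonincreasing array $D\le a$. It supports two operations, with graphs specified by their new edges.

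- **Commit**$(G_{t+1})$ makes $G_{t+1}\supseteq G_t$ the current graph and reports the changes to $D$.
- **Probe**$(H)$, for $H\supseteq G_t$, returns a list of decreases that would turn $D$ into an array $D^H$. It does not change the state.

**Proposition 3.** Let $2\le q\le m^{O(1)}$ be given. Let the committed graphs $G_0\subseteq\dots\subseteq G_{q'}$, with $q'\le q$, be independent of the coins, and let $\mu(v)\ge1+\deg_{G_{q'}}(v)$. The operations can be supported for $t<q$ with the following guarantees.

(a) Always $D\ge d_{G_t}$ and $D^H\ge d_H$. For each fixed $t$ and $H$, w.h.p. $D\le d_{G_t}+\epsilon$ and $D^H\le d_H+\epsilon$. The bounds on $D$ also hold after the last commit.

(b) Let $P_t$ be the largest time of a probe in state $t$ with $G_t\subseteq H\subseteq G_{t+1}$. The time for initialization and commits, plus $\sum_{t<q'}P_t$, has expectation
$$\tilde O(\Gamma(q))\cdot\left(\mu(V)+\frac{1+q'+|G_{q'}\setminus G_0|+\mathrm{drop}(G_0,G_{q'})}{\epsilon}\right).$$
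Every operation takes time $m^{O(1)}$ in the worst case.

Theorem 2 follows at once, because we can take $\mu(V)=O(m)$ and the drop is at most $\mu(V)$. Sections 3–5 prove the proposition. There, $c$ denotes a sufficiently large constant.

## 3. A hierarchy of lazy searches

### 3.1 Searches

A *search* $X$ consists of *prices* $p_X(v)$ and *deadlines* $b_X(v)\le p_X(v)$. A deadline may be $-\infty$.

The *label* of a walk is the price of its first vertex plus its length. A walk with at least one edge is *admissible* if every prefix with at least one edge has label strictly below the deadline of the prefix's last vertex.

We say that $X$ *reaches* $v$ in $G$ if an admissible walk in $G$ ends at $v$. In that case, let $p_X^G(v)=\phi_X^G(v)$ be the least label of such a walk. Otherwise, let $p_X^G(v)=p_X(v)$ and $\phi_X^G(v)=b_X(v)$. Computing these values is called *evaluating* $X$ on $G$.

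Both functions are nonincreasing as $G$ grows, and $v$ is reached exactly when $\phi_X^G(v)<b_X(v)$. For every edge $(u,v)$ of $G$,
$$\phi_X^G(v)\le p_X^G(u)+w(u,v).\tag{1}$$
Indeed, the right side is either at least $b_X(v)$ or the label of an admissible walk.

A *child* of $X$ *created on* $G$ is a search $Y$ with
$$p_Y=p_X^G,\qquad b_Y=f\circ\phi_X^G,$$
for some function $f$ satisfying $f(y)\le y$.

**Lemma 4.** Let $Y$ be such a child and let $H\supseteq G$. Every $Y$-admissible walk in $H$ begins with an edge of $H\setminus G$. If $Y$ reaches $v$ in $H$, then so does $X$, and
$$\phi_X^H(v)\le\phi_Y^H(v)<b_Y(v)\le\phi_X^G(v).$$

*Proof.* The first claim follows from (1). For the second, take a $Y$-admissible walk starting at $u$. If $X$ reaches $u$ in $G$, prepend an optimal $X$-admissible walk to $u$. Since $b_Y\le b_X$, in either case we have an $X$-admissible walk with the same label. ∎

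To evaluate $Y$ on $H$, run Dijkstra's algorithm starting from the edges of $H\setminus G$, and discard every label that is not below its deadline. We store values only for reached vertices. Other prices and deadlines are computed on demand from the ancestors. There will be $O(\log m)$ ancestors, and each $f$ will be computable in $\tilde O(1)$ time. Hence an evaluation on $H\subseteq G_{q'}$ takes time
$$\tilde O\big(1+|H\setminus G|+\mu(\text{reached vertices})\big).$$

### 3.2 The data structure

Choose integers $K\ge2$ and $1\le h=O(\log m)$ with $K^h\ge q$. We keep a tree of searches with depths $0,\dots,h$. The root has $p=b=d_{G_0}$, so its admissible walks also begin with new edges. Initially $D=d_{G_0}$.

At each time $0\le t<q$, we *refresh* the tree. For $i=0,\dots,h-1$ in order, if $K^{h-i-1}$ divides $t$, then every search at depth $i$ does the following:

1. It is evaluated on $G_t$, and $D$ is lowered to the labels found.
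2. It discards its descendants and creates a new *family* of children on $G_t$, using fresh coins.

Sections 4 and 5 give two rules for choosing the family.

Probe$(H)$ evaluates all leaves on $H$ and returns the labels that improve $D$. Commit probes the new graph, applies the decreases, and refreshes the tree.

The lower bounds in Proposition 3(a) follow from the triangle inequality. Also, $D\le p_X$ for every search $X$ in the tree. No information passes from a child to its parent. In particular, once $X$ is fixed, all the functions $\phi_X^{G_t}$ are fixed.

A search created at time $t$ at depth $i$ has *last graph* $G_{\min\{t+K^{h-i},q'\}}$. Let $\mathrm{vol}(X)$ be the $\mu$-weight of the vertices that $X$ reaches in its last graph. The life of a non-leaf search splits into at most $K$ *phases*, one for each family.

If families have at most $M$ members, the total time for evaluations, including $\sum_tP_t$, is
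$$\tilde O(K)\cdot\Big(\mu(V)+M^h\big(1+q'+|G_{q'}\setminus G_0|\big)+\sum_X\mathrm{vol}(X)\Big).\tag{2}$$
The sum is over all searches ever created.

### 3.3 Proving accuracy

Fix $t$, a graph $H\supseteq G_t$, and a vertex $v$. Independently of the coins, fix a path $v_0,\dots,v_r=v$ in $H$ such that the numbers
$$\ell_j=d_{G_0}(v_0)+w(v_0,\dots,v_j)$$
satisfy $\ell_r=d_H(v)$. If $r=0$, then $D(v)$ is already exact. Assume $r\ge1$.

A *corridor* consists of a start index $1\le k\le r$, a shift $z\ge0$, and tolerances $0\le\delta_k\le\dots\le\delta_r$. Write $y_j=\ell_j+z$. The *ceiling* of the corridor is $y_r+\delta_r$. A search $X$ *covers* the corridor if:

- **(C1)** $p_X(v_{k-1})\le y_{k-1}$.
- **(C2)** For every $j\ge k$, either $b_X(v_j)=p_X(v_j)$ or $b_X(v_j)>y_j+\delta_j$.

Condition (C2) implies, for every graph $G$ and every $j\ge k$, that
$$\phi_X^G(v_j)\le y_j+\delta_j\quad\Longrightarrow\quad p_X^G(v_j)=\phi_X^G(v_j).\tag{3}$$
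This holds by definition if $v_j$ is reached. If it is not reached, the premise excludes the second alternative in (C2).

If a leaf $X$ covers a corridor, induction with (C1), (1) and (3) gives $p_X^H(v_j)\le y_j$ for all $j\ge k-1$. Hence $D^H(v)$ is at most the ceiling. For the other searches we use the following lemma.

**Lemma 5.** Let $X$ cover a corridor, and let its current children be created on $G$. Put $p=p_X^G$ and $\phi=\phi_X^G$, and suppose $p(v_r)>y_r+\delta_r$. For $\theta\in[0,1]$, let $k(\theta)\ge k$ be the least index such that
$$\phi(v_j)>y_j+\theta\delta_j\quad\text{for all }k(\theta)\le j\le r.\tag{4}$$
Then $k(\theta)\le r$, and $k(\theta)$ is nondecreasing in $\theta$. Every child satisfies (C1) for the start index $k(\theta)$ and the shift $z+\theta\delta_{k(\theta)}$.

*Proof.* By (3), $\phi(v_r)>y_r+\delta_r$, so $k(\theta)\le r$. Monotonicity is clear. Every child has prices $p$. If $k(\theta)=k$, the last claim follows from (C1) for $X$. Otherwise, let $j=k(\theta)-1$. Minimality and (3) give
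$$p(v_j)=\phi(v_j)\le y_j+\theta\delta_j\le y_j+\theta\delta_{k(\theta)}.\qquad∎$$

For each rule we will define *proper* corridors and prove two properties.

- **(R1)** The root covers a proper corridor with ceiling at most $d_H(v)+\epsilon$.
- **(R2)** In the setting of Lemma 5, if the corridor is proper, then w.h.p. some child covers a proper corridor whose ceiling is no larger.

These imply the upper bounds in Proposition 3(a). Start at the root. If $p(v_r)$ is at most the ceiling, so is $D(v)$, and we stop. Otherwise, descend using (R2), until we stop or arrive at a leaf. At each step, the search, its corridor, $p$ and $\phi$ depend only on coins used higher in the tree. They are therefore independent of the next family's coins. A union bound over depths and vertices bounds $D^H$. The bound on $D$ follows because each commit includes a probe.

Since the root has $b=p=d_{G_0}$, it covers every corridor with $k=1$ and $z=0$.

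## 4. The first rule: $\epsilon\ge1/\mathrm{polylog}\,m$

Choose a power of two $\omega=\Theta(\epsilon/m)$ with $\omega|V|\le\epsilon$. Round all weights and initial labels up to multiples of $\omega$. This raises distances by at most $\epsilon$. We analyze the rounded problem. Running with $\epsilon/2$ and capping the output by the original $a$ then gives the proposition.

Put
$$\gamma=\frac{\epsilon}{4h},\qquad\alpha_i=(1+\gamma)^{2(h-i)},\qquad N=\left\lceil\frac{c\log m}{\gamma}\right\rceil.$$

**The rule.** Each search has an *apex* $x\ge0$, and the root has apex $0$. To create a family, choose the following *offsets*:

- the number $0$;
- for each power of two $\lambda\in[\omega,1/2]$, $N$ independent uniform points of $[\lambda,2\lambda)$.

Each offset $\xi$ gives a child with apex $x'=x+\xi$ and
$$f(y)=\begin{cases}x'+\dfrac{y-x'}{1+\gamma}&\text{if }y>x',\\[4pt]-\infty&\text{otherwise.}\end{cases}$$
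We may take $M=O(N\log m)$ with $M\ge N$.

### Accuracy

A corridor is *proper* for a search at depth $i$ with apex $x$ if, for all $j\ge k$, the number $y_j-x$ is a nonnegative multiple of $\omega$ and
$$\delta_j=(\alpha_i-1)(y_j-x).$$
Property (R1) holds because $\alpha_0\le e^{\epsilon/2}\le1+\epsilon$ and $\ell_r\le1$.

For (R2), let $\beta\in[\alpha_i/(1+\gamma),\alpha_i]$. Define
$$\theta=\frac{\beta-1}{\alpha_i-1}\in[0,1],\qquad k'=k(\theta),\qquad\xi(\beta)=\beta(y_{k'}-x).$$
We claim that a child with offset $\xi(\beta)$ succeeds. Use the start index and shift from Lemma 5, so that $y'_j=y_j+\theta\delta_{k'}$. Then $y'_{k'}=x'$, and $y'_j-x'=\ell_j-\ell_{k'}$ is a multiple of $\omega$. By (4), for $j\ge k'$,
$$\phi(v_j)>x+\beta(y_j-x)=x'+\beta(y'_j-x').$$
Since $\beta/(1+\gamma)\ge\alpha_{i+1}$, the child's deadline at $v_j$ exceeds $x'+\alpha_{i+1}(y'_j-x')$. This is (C2) for the proper tolerances. The new ceiling is at most $x+\beta(y_r-x)\le y_r+\delta_r$, which proves the claim.

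If some $\xi(\beta)$ is zero, the required child always exists. Otherwise, the set $U$ of all values $\xi(\beta)$ lies in $[\omega,1)$, because $x'<\phi(v_{k'})\le1$. The function $\ln\xi(\beta)$ is $\ln\beta$ plus a nondecreasing step function. It is therefore injective, and
$$\int_U\frac{d\xi}{\xi}=\ln(1+\gamma).$$
The probability that no offset lies in $U$ is at most
$$\exp\Big(-N\sum_\lambda\frac{|U\cap[\lambda,2\lambda)|}{\lambda}\Big)\le(1+\gamma)^{-N}=m^{-\Omega(c)}.$$
This proves (R2).

### Running time

Fix a search $X$ with apex $x$ and a vertex $v$. Consider a phase during which $\phi_X(v)$ goes from $x+g$ to $x+g'$. Suppose a child of this phase with offset $\xi$ reaches $v$. Lemma 4 gives $\xi<g$ and $g'<\xi+(g-\xi)/(1+\gamma)$. Thus $g>0$, $g'<g$, and
$$g-\frac{2(g-g')}{\gamma}<\xi<g.$$

For a phase with $g>0$ and $g'<g$, put $\rho=\min\{1/2,(g-g')/g\}$. The expected number of its children that reach $v$ is $O(M\rho/\gamma)$. This is trivial if $\rho\ge\gamma/4$. Otherwise, the displayed interval has length $2\rho g/\gamma$ and lies in $(g/2,g)$, where the sampling intensity is at most $4N/g$.

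The sum of $\rho$ over these phases is $O(\log m)$. The phases with $g\ge\omega$ contribute at most $1+\ln(1/\omega)$, because $g\le1$ and $g'\le e^{-\rho}g$. At most two have $0<g<\omega$, because each strictly decreases $\phi_X(v)$ to a multiple of $\omega$.

By Lemma 4, children reach only vertices that $X$ reaches in its last graph. Summing over all children that $X$ ever has,
$$\mathbb E\sum_Y\mathrm{vol}(Y)\le B\,\mathrm{vol}(X),\qquad B=O(M\log m/\gamma)=\mathrm{polylog}\,m.$$
The expected total volume at depth $i$ is therefore at most $B^i\mu(V)$.

Choose $h=\lceil\sqrt{\log q/\log\log m}\rceil$ and $K=\lceil q^{1/h}\rceil$. Then
$$K(M^h+B^h)=\tilde O\big(2^{O(\sqrt{\log q\log\log m})}\big).$$
Now (2) gives the expected time in Proposition 3(b) for this range of $\epsilon$. The worst-case bound holds because $M^h=m^{o(1)}$.

## 5. The second rule: arbitrary $\epsilon$

The first rule loses a power of $1/\epsilon$ at every depth. The second avoids this by rounding labels to a random nonuniform grid. Each family has a single member, so $M=1$.

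Let $h=\lceil(\log q/\log\log m)^{1/3}\rceil$. Let $R\ge2$ be the least power of two that is at least $q^{1/h^2}$, and let $S$ be the least power of two greater than $h^2$. Put
$$K=R^h,\qquad\omega=\epsilon(4SRK)^{-h}.$$
Then $K^h\ge q$ and $1/\omega=m^{O(1)}$. Weights are not rounded in this section.

For an integer $j$ and a power of two $\lambda\in[\omega,1]$, call $[j\lambda,(j+1)\lambda)$ a *cell* and $[j\lambda,(j+3)\lambda)$ a *window*. Each search $X$ stores a set $\mathcal C_X$ of cells. The root stores all cells of length $\epsilon$ in $[0,1+2\epsilon)$.

**The rule.** A child $Y$ of $X$ is created as follows.

1. For each $s=1,\dots,h$, sample every window independently with probability $\min\{1,c\log m/R\}$. Let $Z_s$ be the union of the sampled windows. Put $U_s=Z_1\cap\dots\cap Z_s$ and $U_0=\mathbb R$.
2. For each $C\in\mathcal C_X$ and each $0\le s\le h$, split $C$ into cells of length $|C|/(4SR^{s+1})$. Put into $\mathcal C_Y$ those whose left endpoint lies in $U_s$.
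3. Let $f(y)=y$ if $y\in U_h$. Otherwise, let $f(y)$ be the largest left endpoint of a cell of $\mathcal C_Y$ that is at most $y$. Zero is always a left endpoint, so this is defined for $y\ge0$.

Coins are drawn on demand and remembered. A point lies in $O(\log m)$ windows, so membership in $U_s$ can be tested in $\tilde O(1)$ time. For the same reason, every fixed $y$ satisfies
$$\Pr[y\in U_s]\le(\Lambda/R)^s,\qquad\text{where }2\le\Lambda=O(\log^2m).\tag{5}$$
The expected number of cells produced by one cell of $\mathcal C_X$ is therefore at most
$$\sum_{s=0}^h4SR\Lambda^s\le B_0:=8SR\Lambda^h.$$

The possible cell lengths at depth $i$ are $\epsilon(4SR)^{-i}R^{-e}$ for integers $0\le e\le ih$. There are at most $S$ of them, and all are at least $\omega$.

### Accuracy

A corridor is *proper* for $X$ if, for every $j\ge k$:

- $\delta_j$ is a possible cell length at the depth of $X$; and
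- every cell of length $\delta_j$ that meets $[y_k,y_j+\delta_j]$ belongs to $\mathcal C_X$.

Property (R1) holds with all $\delta_j=\epsilon$. We prove (R2) in three steps.

**Step 1: nested intervals.** The function $\theta\mapsto\delta_{k(\theta)}$ is nondecreasing and takes at most $S$ values. It therefore has a constant value $\delta$ on some interval $[\theta_0,\theta_0+1/S]\subseteq[0,1]$.

Put $\zeta_0=\theta_0\delta$ and $\Delta_s=\delta/(SR^s)$, and note that $\Delta_h\ge\omega$. For $\zeta\in[\zeta_0,\zeta_0+\Delta_0]$, define
$$k[\zeta]=k(\zeta/\delta),\qquad x(\zeta)=y_{k[\zeta]}+\zeta.$$
By (4), $x(\zeta)\in[0,1)$. Also, $x(\zeta')-x(\zeta)\ge\zeta'-\zeta$ whenever $\zeta'\ge\zeta$.

We claim that w.h.p. we can successively choose, for $s=1,\dots,h$, a number
$$\zeta_s\in\{\zeta_{s-1}+e\Delta_s:e=0,\dots,R/2-1\}$$
such that, with $\bar\zeta_s=\zeta_s+\Delta_s$,
$$I_s:=[x(\zeta_s)-\Delta_s,\ x(\bar\zeta_s)]\subseteq Z_s.$$

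For the $R/2$ candidates, the *cores* $[x(\zeta_s),x(\bar\zeta_s)]$ have disjoint interiors and lengths in $[\Delta_s,1)$. Round a core's length up to a power of two $\lambda$. The corresponding $I_s$ has length at most $2\lambda$, so it lies in a window of length $3\lambda$. Assign that window to the candidate.

A window is assigned to at most five candidates, since each of their cores is longer than $\lambda/2$. So there are at least $R/10$ distinct assigned windows. They are determined before $Z_s$ is sampled, and with probability $1-m^{-\Omega(c)}$ at least one is sampled. This proves the claim.

The intervals $I_s$ are nested, so $I_s\subseteq U_s$. From now on put $\zeta=\zeta_h$. Each $[\zeta_s,\bar\zeta_s]$ lies in the lower half of its predecessor, so
$$\zeta_s\le\zeta\quad\text{and}\quad\zeta+\Delta_s/2\le\bar\zeta_s\le\delta\qquad(1\le s\le h).\tag{6}$$

**Step 2: the new corridor.** Let $k'=k[\zeta]$ and $y'_j=y_j+\zeta$. Lemma 5 gives (C1).

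For $j\ge k'$, let $s(j)$ be the largest $s\in\{1,\dots,h\}$ with $j<k[\bar\zeta_s]$, or $0$ if there is none. Define
$$\delta'_j=\frac{\delta_j}{4SR^{s(j)+1}}.$$
These tolerances are nondecreasing, because $s(j)$ is nonincreasing. Fix $j\ge k'$, write $s=s(j)$, and note that $\delta_j\ge\delta$.

If $s<h$, then (6) gives
$$\zeta+2\delta'_j\le\frac{\delta_j}{\delta}\Big(\zeta+\frac{\Delta_{s+1}}2\Big)\le\frac{\bar\zeta_{s+1}}{\delta}\,\delta_j\le\delta_j.$$
Since $j\ge k[\bar\zeta_{s+1}]$, inequality (4) yields
$$\phi(v_j)>y'_j+2\delta'_j\qquad\text{if }s<h.\tag{7}$$

If $s\ge1$, then $k[\zeta]\le j<k[\bar\zeta_s]$, so $\delta_j=\delta$. Now (6) gives $\zeta+2\delta'_j\le\bar\zeta_s\le\delta_j$. Thus $y'_j+2\delta'_j\le x(\bar\zeta_s)$. Since also $y'_{k'}=x(\zeta)\ge x(\zeta_s)$, the following interval lies in $I_s$, and hence
$$[y'_{k'}-\delta'_j,\ y'_j+2\delta'_j]\subseteq U_s.\tag{8}$$
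For $s=0$, (8) is trivial.

In every case we have shown
$$y'_j+2\delta'_j\le y_j+\delta_j.\tag{9}$$
In particular, the ceiling does not increase.

**Step 3: properness and (C2).** Take a cell of length $\delta'_j$ that meets $[y'_{k'},y'_j+2\delta'_j]$. By (9) and the properness of the old corridor, it lies in a cell of $\mathcal C_X$ of length $\delta_j$. By (8), its left endpoint lies in $U_s$. It therefore belongs to $\mathcal C_Y$. This shows that the new corridor is proper.

Suppose $\phi(v_j)\ge y'_j+2\delta'_j$. The cell of length $\delta'_j$ containing $y'_j+2\delta'_j$ belongs to $\mathcal C_Y$, and its left endpoint exceeds $y'_j+\delta'_j$. Hence $b_Y(v_j)>y'_j+\delta'_j$.

Otherwise, $s=h$ by (7). By (4), $\phi(v_j)>y'_j$, so (8) gives $\phi(v_j)\in U_h$. Hence $b_Y(v_j)=\phi(v_j)$. By (9) and (3), this equals $p_Y(v_j)$.

Both cases give (C2), which proves (R2).

### Running time

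If $X$ reaches $v$ in its last graph $H$, let $n_X(v)$ be one plus the number of cells of $\mathcal C_X$ that meet $(\phi_X^H(v),b_X(v)]$. Otherwise, let $n_X(v)=0$. Then $\mathrm{vol}(X)\le\sum_v\mu(v)n_X(v)$, and
$$\sum_v\mu(v)n_{\rm root}(v)\le3\mu(V)+\mathrm{drop}(G_0,G_{q'})/\epsilon.\tag{10}$$

Fix $X$ and $v$. If $n_X(v)=0$, no child reaches $v$. Otherwise, consider a phase with child $Y$, during which $\phi_X(v)$ goes from $g$ to $g'$. Let $e_Y$ count the cells of $\mathcal C_Y$ with left endpoint in $(g',g]$. Let $\chi_Y$ be the indicator of $g\in U_h$.

If $Y$ reaches $v$, Lemma 4 gives $f(g)\in(g',g]$, so $e_Y+\chi_Y\ge1$. Each cell counted in $n_Y(v)$ either has its left endpoint in $(g',g]$ or contains the final value of $\phi_Y(v)$. At most $S$ cells contain that value. Hence, whether or not $Y$ reaches $v$,
$$n_Y(v)\le(S+2)(e_Y+\chi_Y).$$

Given $X$, the intervals $(g',g]$ of its phases are fixed and disjoint. They lie in the interval that defines $n_X(v)$. Each candidate cell in step 2 of the rule can therefore be counted in at most one phase, and only if its parent cell is counted in $n_X(v)$. Together with (5), this gives
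$$\sum_Y\mathbb E\,e_Y\le B_0\big(n_X(v)-1\big),\qquad\sum_Y\mathbb E\,\chi_Y\le K(\Lambda/R)^h=\Lambda^h\le B_0.$$
Thus $\mathbb E\sum_Yn_Y(v)\le B\,n_X(v)$, where $B=(S+2)B_0$. The expected total volume at depth $i$ is at most $B^i$ times the right side of (10).

Creating a child of $X$ takes time $\tilde O(RK|\mathcal C_X|)$. At depth $i$ we have $\mathbb E|\mathcal C_X|\le3B_0^i/\epsilon$. At most $q'+1$ children are created at each depth.

Adding this to (2) gives the bound of Proposition 3(b) with factor $\tilde O(RKB^h)$. Finally,
$$\log(RKB^h)=O\Big(\frac{\log q}{h}+h^2\log\log m\Big)=O\big((\log q)^{2/3}(\log\log m)^{1/3}+\log\log m\big).$$
The worst-case bound holds because a search stores only $O(1/\omega)$ cells. This completes the proofs of Proposition 3 and Theorem 2. ∎

## 6. From predictions to batches

We now prove Theorem 1. Every copy of the batch structure that we use will receive only $O(\kappa^2\log m)$ batches.

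### 6.1 Two deterministic tools

The *restriction* of a problem to $(A,D)$ has initial labels $D$ and keeps only the edges whose head lies in $A$. Labels outside $A$ never change, so we store only $A$ and the tails of the retained edges.

**Lemma 6.** Let $G^-\subseteq G\subseteq G^+$ and $d_{G^-}\le D\le a$. Suppose $D(v)\le d_{G^+}(v)+\delta$ for all $v\notin A$. Then the distances $d'$ of the restriction satisfy $d_G\le d'_G\le d_G+\delta$.

*Proof.* The lower bound follows from $D\ge d_G$. For the upper bound, take an optimal path in $G$ and start at its last vertex $u\notin A$, where $D(u)\le d_G(u)+\delta$. If there is no such vertex, the whole path is retained, and we use $D\le a$. ∎

**Lemma 7.** Let $H_0\subseteq\dots\subseteq H_r$ be given in advance, with $r=O(m)$ and $\mu\ge1+\deg_{H_r}$. In time
$$\tilde O\big(1+r+\mu(V)+\mathrm{drop}(H_0,H_r)/\epsilon\big)$$
we can compute arrays $a\ge E_0\ge\dots\ge E_r$ with $d_{H_i}\le E_i\le d_{H_i}+\epsilon$. The output is a list of changes sorted by index. Each change at a vertex comes with a copy of the list of edges of $H_r$ entering it.

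*Proof.* Put $\epsilon'=\epsilon/\lceil\log_2(r+2)\rceil$. A recursive call has an interval $[i,j]$, a problem, and a set of live vertices. Initially these are $[0,r]$, the given problem, and $V$.

The call computes its problem's distances $d_i,d_j$ at the two endpoints and records them for the live vertices. If $j-i\ge2$, it sets
$$A=\{v:d_i(v)-d_j(v)>\epsilon'\}.$$
It then recurses on both halves of the interval, with the restriction to $(A,d_i)$ and live set $A$. Let $E_l(v)$ be the least value recorded for $v$ at an index at most $l$.

By Lemma 6, each level adds error at most $\epsilon'$. Every index is an endpoint of some call. A vertex that is not live in that call has a value already recorded at the left endpoint of an ancestor. This proves accuracy.

A call takes time $\tilde O(1+\mu(\text{live vertices}))$, including its output. Restriction preserves $d_i$ and does not decrease $d_j$. So the differences $d_i(v)-d_j(v)$, summed over the calls at one depth, are at most $d_{H_0}(v)-d_{H_r}(v)$. Thus $v$ belongs to at most $(d_{H_0}(v)-d_{H_r}(v))/\epsilon'$ sets $A$ per depth. The time bound follows. ∎

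### 6.2 Segments and forecasts

Now let $G_t$ consist of the first $t$ actual edges. Let $\mu(v)$ be one plus the degree of $v$ in $\sigma\cup\hat\sigma$, so that $\mu(V)=O(m)$.

Fix a guess $k$ for $\kappa$. Call time $t$ a *surprise* if either

- $e_t\notin\{\hat e_i:|i-t|\le k\}$; or
- $t>k$ and $\hat e_{t-k}\notin G_t$.

If $k\ge\kappa$, there are at most $3\kappa$ surprises. To see this, let $\tau$ attain the minimum defining $\kappa$. In a surprise of the first kind, $e_t$ is in $\mathrm{HIGH}(\tau)$ or is an unpredicted edge among the last $\tau$ insertions. This happens at most $\kappa$ times. In the second kind, $\hat e_{t-k}$ is in $\mathrm{HIGH}(\tau)$ or never arrives. The number of predicted edges that never arrive equals the number of unpredicted edges, which is at most $\kappa$.

Start with $k=2$. At the $(3k+1)$-st surprise, abandon the run, double $k$, and replay the history. There are $O(\log m)$ runs, all with $k\le2\kappa$. It suffices to analyze one run on a fixed prefix with at most $3k$ surprises.

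Split this prefix into at most $3k+1$ *segments* $[t_0,t_1]$. Each $t_0$ is zero or a surprise, and $(t_0,t_1]$ contains no surprise. For a segment, define the *forecasts*
$$F_j=G_{t_0}\cup\{\hat e_i:t_0-k<i\le j\}\qquad(t_0-k\le j\le m+k),$$
ignoring indices $i$ outside $[1,m]$. They are known at time $t_0$. The absence of surprises gives
$$F_{t-k}\subseteq G_t\subseteq F_{t+k}\qquad(t_0\le t\le t_1).\tag{11}$$

### 6.3 The algorithm

We keep two independent copies of the batch structure, the *scout* and the *backup*. The scout has $q=3k+1$ and commits $G_{t_0}$ at the start of every segment after the first. Write $D$ for its array.

The output array holds the least upper bound supplied so far for each vertex, including the entries of $D$. No subroutine reads the output array.

**Plans.** The procedure Plan$(j)$ does the following.

1. Probe the scout on $F_j$, and let $A=\{v:D^{F_j}(v)<D(v)-2\epsilon\}$.
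2. Restrict the problem to $(A,D)$.
3. Apply Lemma 7 to the restricted chain $F_{t_0-k},\dots,F_j$.

The result is a sequence of arrays $E_{t_0-k},\dots,E_j$, stored as changes to $D$.

There are polynomially many forecasts, all fixed by the input. So w.h.p. the scout is accurate on all of them and on all committed graphs. On this event, Lemma 6 with $\delta=3\epsilon$ and Lemma 7 give
$$d_{F_i}\le E_i\le d_{F_i}+4\epsilon.\tag{12}$$
The lower bound holds regardless of the coins.

**Blocks.** A completed Plan$(j)$ can serve the times of the segment up to $j-k$. Group the times it serves into consecutive blocks of length $k$, the last possibly shorter.

For a block $[t,t']$, lower the output array to $E_{t-k}$ by advancing through the list of changes. Let
$$A'=\{v:E_{t'+k}(v)<E_{t-k}(v)\}.$$
Restrict the original problem to $(A',E_{t-k})$. Run a fresh batch structure with $q=k$ on the restricted graphs $G_t,\dots,G_{t'}$, and pass its estimates to the output. Stop early if the segment ends.

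By (11), (12) and Lemma 6, the restriction has error at most $4\epsilon$. The output therefore has error at most $5\epsilon$ w.h.p.

**Budgets.** A plan may be expensive because of edges that never arrive. To control this, we process a segment in rounds with budgets $T=1,2,4,\dots$.

A round begins with a binary search in which each plan is aborted after $T$ steps. It finds an index $j$ such that Plan$(j)$ finished and Plan$(j+1)$ did not. By convention, index $t_0-k-1$ always finishes and index $m+k+1$ never does. The search needs no monotonicity of running times.

Each time $t$ of the segment is then handled as follows.

- If $t\le j-k$, serve it by blocks from Plan$(j)$.
- If $j-k<t\le j+k$, commit $G_t$ to the backup and pass its changes to the output.
- If $t>j+k$, start the next round and try again.

The rounds, the block problems and the backup's batches depend only on the input and the scout's coins. Conditioned on those coins, Proposition 3 applies to the backup and to every block structure. A union bound proves correctness. The backup's parameter $q$ is determined next.

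### 6.4 Running time

For a segment, let $C\ge1$ bound the time of Plan$(i)$ for all $i\le t_1-k$. If a round is followed by another, then $j+1\le t_1-k$ and Plan$(j+1)$ exceeded the budget. So every budget is at most $2C$, and all planning in the segment takes time $\tilde O(C)$.

We can always take $C=m^{O(1)}$, so a segment has $O(\log m)$ rounds. Each round makes at most $2k$ backup commits. We therefore give the backup $q=O(k^2\log m)$. It also makes at most $m+1$ commits in total, so its expected time is
$$\tilde O\big(\Gamma(O(k^2\log m))\,m/\epsilon\big).\tag{13}$$

For the remaining costs, assume that the scout is accurate. The failure event contributes negligibly to the expectation, since the worst-case time is polynomial.

**Cost of plans.** Let $i\le t_1-k$. By (11), $F_i\subseteq G_{t_1}$. Every vertex of the set $A$ in Plan$(i)$ satisfies
$$d_{G_{t_1}}(v)\le D^{F_i}(v)<D(v)-2\epsilon\le d_{G_{t_0}}(v)-\epsilon.$$
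Hence $\mu(A)\le\mathrm{drop}(G_{t_0},G_{t_1})/\epsilon$. The decrease of such a vertex in the restricted problem is at most $D(v)-d_{G_{t_1}}(v)$, which is at most twice its true decrease over the segment.

The restricted problem has size $O(\mu(A))$. Applying Lemma 7 with its own degrees, we can take
$$C=\tilde O\big(P+1+t_1-t_0+\mathrm{drop}(G_{t_0},G_{t_1})/\epsilon\big),$$
where $P$ is the largest time of a scout probe on a graph between $G_{t_0}$ and $G_{t_1}$.

For the analysis, append the run's last graph to the scout's commits. Proposition 3(b) then bounds the expected sum of the values $P$. The drops over all segments sum to $O(m)$. Thus the scout's time and the sum of all budgets have expectation
$$\tilde O\big(\Gamma(3k+1)\,m/\epsilon\big).\tag{14}$$

**Cost of blocks.** Within a round, each change in the plan lies in the index range $(t-k,t'+k]$ of $O(1)$ blocks. The plan listed the entering edges with every change, and it finished within $T$ steps. The block problems of the round therefore have total size $O(T)$. They can be built in time $\tilde O(T)$, plus $\tilde O(1)$ per block.

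Apply Proposition 3(b) to each block with its own degrees. Within a block, the decrease of a vertex of $A'$ exceeds its true decrease by at most $4\epsilon$, and other vertices do not decrease. After division by $\epsilon$, the excess is bounded by a constant times the size of the block problem. Blocks are disjoint in time, so their true drops, insertions and commits each sum to $O(m)$. By (14), the expected time of all blocks is
$$\tilde O\big(\Gamma(k)\,\Gamma(3k+1)\,m/\epsilon\big).\tag{15}$$

Since $k\le2\kappa$, each of (13), (14) and (15) is $\tilde O(\Gamma(\kappa)m/\epsilon)$, after enlarging the constant in the exponent of $\Gamma$. Summing over the guesses $k$ and the $O(\log(nW))$ distance scales proves Theorem 1. ∎
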